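# The Shafarevich conjecture for every Newton polytope, and for subvarieties of semiabelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every lattice polytope Δ, in every dimension, we prove that only finitely many Δ-nondegenerate hypersurfaces over a number field have good reduction outside a given finite set of primes, up to translation. This follows from a finiteness theorem for smooth subvarieties of any codimension in any semiabelian variety. No hypothesis on monodromy or Hodge numbers is needed.

## 1. Results

Let $K\subset\overline{\mathbb Q}\subset\mathbb C$ be a number field and $S$ a finite set of its primes. Let $\Delta\subset\mathbb R^n$ be a lattice polytope and $f$ a Laurent polynomial supported in $\Delta$. For a face $\tau$, including the vertices and $\Delta$ itself, let $f_\tau$ be the sum of the terms with exponent in $\tau$.

Over a field, $f$ is *Δ-nondegenerate* if no $f_\tau$ vanishes together with all its partial derivatives at a geometric point of $\mathbb G_m^n$. Over $\mathcal O_S$, it has *good reduction* if it is Δ-nondegenerate modulo every prime of $\mathcal O_S$.

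### Previous work

The following results use the method of Lawrence and Venkatesh [LV].

* **Tori.** Ji [Ji] proved finiteness up to translation for primitive nondegenerate hypersurfaces with good reduction, assuming big convolution monodromy and two inequalities on adjoint Hodge numbers. He verified these hypotheses for $n\ge 500000$ and Δ a large box with a small corner removed and prime normalized volume. He expected a much wider result and raised the semiabelian case as a question.
* **Abelian varieties.** Lawrence and Sawin [LS] treated smooth ample hypersurfaces in abelian varieties of dimension at least 4, and of dimension 3 under a numerical condition. Krämer and Maculan [KM1, KM2] treated $d$-dimensional varieties with an unramified map to a $g$-dimensional abelian variety. They assume an ample normal bundle, $d<(g-1)/2$ and numerical conditions, and they exclude products and symmetric powers of curves.

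### New results

**Theorem 1.** *For every $n$ and every Δ, the Laurent polynomials over $\mathcal O_S$ with good reduction form finitely many orbits under $f(x)\mapsto c\,f(t_1x_1,\dots,t_nx_n)$, where $c,t_i\in\mathcal O_S^\times$.*

After enlarging $S$ to make $\mathcal O_S$ principal, every hypersurface with good reduction has such an equation. So this is Ji's finiteness theorem with the monodromy, numerical and primitivity hypotheses removed.

A *log smooth family* over $B$ is a complement $Y=\overline Y\setminus D$. Here $\overline Y\to B$ is smooth and projective with geometrically connected fibres, and $D$ is a relative simple normal crossing divisor, possibly empty.

**Theorem 2.** *Let $\mathcal B$ be a separated $\mathcal O_S$-scheme of finite type and $Y\to\mathcal B_K$ a log smooth family. Let $a\colon Y\to G$ be a morphism to a semiabelian variety over $K$. Let $b$ range over the points of $\mathcal B(\mathcal O_S)$ for which $Y_b\to G$ is finite and unramified (for instance, a closed embedding). Then the subvarieties $a(Y_b)$ form finitely many classes under translation by $G(\overline{\mathbb Q})$.*

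**Corollary 3.** *Let $\mathcal X/\mathcal O_S$ be an abelian scheme or a smooth projective toric scheme, with an ample line bundle. Consider the closed subschemes of $\mathcal X$ that are smooth over $\mathcal O_S$, with geometrically connected fibres and a given Hilbert polynomial. In the toric case, require each fibre to be transverse to all torus orbits. Their generic fibres form finitely many translation classes over $\overline{\mathbb Q}$.*

**Corollary 4.** *Consider the smooth closed subschemes of $\mathbb P^n_{\mathcal O_S}$ with a given Hilbert polynomial whose generic fibre is geometrically connected and has globally generated cotangent bundle. These generic fibres form finitely many $\overline{\mathbb Q}$-isomorphism classes.*

### Method

As in [LS], we twist cohomology by torsion characters of $\pi_1(G)$ and use long Frobenius orbits of characters. We never determine a monodromy group. Instead we apply the method of [LV] to its Lie algebra.

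Section 2 shows that, if integral points are dense, then on average a Frobenius orbit of simple factors contains only boundedly many noncompact ones. The key step extends the generic semisimplicity argument that [LV] use for curves. Sections 3–5 show that a family which is not a family of translates violates this bound.

## 2. An arithmetic inequality

Assume $K/\mathbb Q$ is Galois. Let $B$ be a smooth, geometrically connected, quasi-projective $K$-variety of dimension $e\ge1$. Assume it has a finite type model $\mathcal B$ with $\mathcal B(\mathcal O_S)$ Zariski dense. We may enlarge $S$ freely.

Let $Z\to B$ be smooth and projective, with an action over $B$ of a finite commutative $K$-group scheme $A$. Let $\Xi$ be a set of complex characters of $A(\overline{\mathbb Q})$. Assume $\Xi$ is stable under the action of $\mathrm{Gal}_K$ on $A(\overline{\mathbb Q})$ and under Galois conjugation of values. It then cuts out a summand $H$ of the degree $d$ cohomology of $Z/B$ in the Betti, de Rham and étale realizations. Write $H_{\mathbb C}=\bigoplus_{\chi\in\Xi}H_\chi$, and suppose every $H_\chi$ has rank at most $N$.

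The Lie algebra $\mathfrak g$ of the complex algebraic monodromy group of $H$ is semisimple [D2, 4.2.9]. Write $\mathfrak g=\bigoplus_{j\in J}\mathfrak g_j$ with $\mathfrak g_j$ simple, and put
$$\Xi_j=\{\chi\in\Xi:\ \mathfrak g_j\text{ acts nontrivially on }H_\chi\}.$$
Then $\dim\mathfrak g_j\le N^2$, and each $\chi$ lies in at most $N^2$ of the sets $\Xi_j$.

The algebra $\mathfrak g$ underlies a weight zero sub-Hodge structure of $\operatorname{End}H$, by (a) below. Its Hodge grading is a derivation, so it equals $\operatorname{ad}(\sum h_j)$ with $h_j\in\mathfrak g_j$. Call $j$ *active* if $h_j\neq0$. For inactive $j$, the Hermitian form given by the polarization is definite on $\mathfrak g_j$. Therefore:

> **(2.1)** If a monodromy element preserves $\mathfrak g_j$ and has an eigenvalue on it of absolute value $\ne1$, then $j$ is active.

Call an automorphism $\sigma$ of $A(\overline{\mathbb Q})$ *admissible* if infinitely many primes $v$ of $K$ satisfy both of the following conditions.

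* The Frobenius of $v$ in $\mathrm{Gal}(K/\mathbb Q)$ is a complex conjugation.
* Some Frobenius element at $v$ in $\mathrm{Gal}_K$ acts on $A(\overline{\mathbb Q})$ as $\sigma$.

Let $\operatorname{per}(j)$ be the least $k\ge1$ with $\sigma^k\Xi_j=\Xi_j$. Put $c_0=e+N^4+1$ and $C=c_0(dN^2+1)$.

**Proposition 5.** *If $\sigma$ is admissible, then for every $s$,*
$$\#\{j\text{ active}:|\Xi_j|=s\}\ \le\ C\sum_{j:\,|\Xi_j|=s}\frac1{\operatorname{per}(j)}.$$

### 2.1. Ingredients

**(a) Realizations of $\mathfrak g$.** By the theorem of the fixed part [D2, 4.1.1], the monodromy invariants in $H_b^{\otimes k}$ are the image of the cohomology of a smooth projective compactification of the $k$-fold fibre power of $Z/B$. The monodromy group is reductive and $H$ is self-dual. Hence $\mathfrak g$ is the annihilator of these invariants, and finitely many $k$ suffice.

For $b\in B(K)$, the same recipe defines Lie algebras $\mathfrak g_{b,\mathrm{dR}}$ over $K$ and $\mathfrak g_{b,p}$ over $\mathbb Q_p$. The latter is a $\mathrm{Gal}_K$-subrepresentation of $\operatorname{End}H^d_{\text{ét}}(Z_{b,\overline{\mathbb Q}},\mathbb Q_p)$.

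Enlarge $S$ so that $\mathcal B$ is smooth and all these data have good reduction. Choose $v$ as in the definition of admissibility, above an odd prime $p$ that is unramified in $K$ and lies below no prime of $S$. Identify $\overline{K_v}$ with $\mathbb C$ over $\overline{\mathbb Q}$, using the place of $\overline{\mathbb Q}$ that gives $\sigma$.

Write $\mathbf D=D_{\rm cris}(\cdot|_{\mathrm{Gal}_{K_v}})\otimes_{K_v}\mathbb C$. It carries a filtration and the *linear* Frobenius $\varphi$, which is the $[K_v:\mathbb Q_p]$-th power of the semilinear one. The crystalline comparison isomorphism is functorial and respects products. So for integral $b$ it gives an isomorphism of filtered Lie algebras
$$\mathbf D(\mathfrak g_{b,p})=\mathfrak g_{b,\mathrm{dR}}\otimes_K\mathbb C.$$

**(b) The period map.** Choose a residue disc at $v$ containing a Zariski dense set $\Sigma$ of integral points, and take the base point $b_0$ in $\Sigma$. Gauss–Manin parallel transport is given by power series over $K$. They converge on the polydisc of radius $|p|$, and the transport commutes with Frobenius [LV, §3]. It also preserves the $A$-action and the invariants in (a). So for $b\in\Sigma$,
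$$\mathbf D(\mathfrak g_{b,p})\cong(\mathfrak g,\varphi,F(b)),$$
where the Lie automorphism $\varphi$ does not depend on $b$.

The linear Frobenius on cohomology is induced by the Frobenius endomorphism of the special fibre. It therefore permutes the $A$-eigenspaces through $\sigma^{\pm1}$. Thus $\varphi$ permutes $J$, preserves $|\Xi_j|$, and the orbit of $j$ has length at least $\operatorname{per}(j)$.

Let $X_j$ be the flag variety of filtrations of $\mathfrak g_j$ conjugate under the adjoint group to the one defined by $h_j$. Put $X=\prod X_j$. For active $j$ we have $\dim X_j\ge1$. The complex period map takes values in $X$, because the conjugacy class of $\sum h_j$ is locally constant. The map $F=(F_j)$ has the same Taylor series, so it too takes values in $X$.

**(c) Galois representations.** We use two facts from [LV, §2].

* *Faltings's finiteness lemma.* The representations $H^d_{\text{ét}}(Z_{b,\overline{\mathbb Q}},\mathbb Q_p)$, for $b\in\Sigma$, have finitely many semisimplifications.
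* *Purity.* For a filtered space put $\deg=\sum_i i\dim\operatorname{gr}^i$. Let $\mathfrak u$ be a $\mathbb Q_p$-representation of $\mathrm{Gal}_K$ that is unramified almost everywhere, crystalline above $p$ and pure of weight zero. Then $\deg\mathbf D(\mathfrak u)=0$.

The second fact uses our choice of $v$. The determinant of $\mathfrak u$ comes from an algebraic Hecke character of weight zero, so its Hodge–Tate weights at $v$ and at the conjugate place sum to zero. These two places coincide.

**Lemma 6** (cf. [LV, §9]). *If $W\subset X$ is closed of codimension $>e$, then $\{b\in\Sigma:F(b)\in W\}$ is not Zariski dense.*

*Proof.* The variety $X$ is the compact dual of the period domain of the connected monodromy group. By the Ax–Schanuel theorem [BT, Theorem 1.1], applied to $B\times W$, each analytic component of the preimage of $W$ under the complex period map lies in a proper algebraic subvariety of $B$.

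In the $v$-adic polydisc, $F^{-1}(W)$ has finitely many irreducible components, since Tate algebras are noetherian. Take one that contains a point $b_1\in\Sigma$, and move the base point to $b_1$. This changes $F$, $X$ and $W$ by a constant isomorphism of Lie algebras. The complex and $v$-adic period maps now have the same Taylor series at $b_1$.

By the first paragraph and the analytic Nullstellensatz, some nonzero algebraic function lies in the ideal of the formal germ of $F^{-1}(W)$ at $b_1$. Clearing denominators, we may take it regular on the polydisc. It then vanishes on the chosen component. ∎

**Lemma 7.** *Let $j$ be active and let $0\ne\mathfrak u\subsetneq\mathfrak g_j$ be a subspace. Then $\{F\in X_j:\deg(\mathfrak u,F)\ge0\}$ is a proper closed subset of $X_j$.*

*Proof.* Let $w\in\bigwedge^{\dim\mathfrak u}\mathfrak g_j$ be the Plücker vector of $\mathfrak u$. The inequality says that $w\in F^0$, which is a closed condition on the pair $(\mathfrak u,F)$.

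Suppose it holds for all $F$. Then $h_j$ has only nonnegative eigenvalues on the representation generated by $w$. Its trace there is zero, so it acts as zero. By simplicity, $\mathfrak g_j$ kills $w$. Hence $\mathfrak u$ is an ideal, a contradiction. ∎

### 2.2. Proof of Proposition 5

Call a $\varphi$-stable subset $J'\subset J$ *large* if
$$\#\{j\in J'\text{ active}\}>C\cdot\#(J'/\varphi).$$
Suppose the proposition fails for $s$. By (b), the set $J_s=\{j:|\Xi_j|=s\}$ is large.

**Step 1: choosing an ideal.** For $b\in\Sigma$, decompose $\mathfrak g_{b,p}$ into minimal $\mathrm{Gal}_K$-stable ideals $\mathfrak h$. The group $\mathrm{Gal}_K\times\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ permutes the simple ideals of $\mathfrak h\otimes\overline{\mathbb Q}_p$ transitively. It also permutes the $A$-eigenspaces. So these simple ideals all act nontrivially on the same number of eigenspaces.

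Over an algebraic closure of $B_{\rm dR}$, the comparison isomorphism matches simple ideals with simple ideals, and eigenspaces with eigenspaces. Hence $\mathbf D(\mathfrak h)=\bigoplus_{j\in J(\mathfrak h)}\mathfrak g_j$, where $J(\mathfrak h)$ is $\varphi$-stable and $|\Xi_j|$ is constant on it.

Thus $J_s$ is a disjoint union of sets $J(\mathfrak h)$, and one of them is large. Call the corresponding ideal $\mathfrak h_b$. Replacing $\Sigma$ by a dense subset, we may assume that $J'=J(\mathfrak h_b)$ is independent of $b$.

**Step 2: $\mathfrak h_b$ is generically a semisimple Galois representation.** Let $O\subset J'$ be a $\varphi$-orbit, and let $T\subset O$ consist of $c_0$ active indices. Fix $j_0\in O$, and write each $j\in T$ as $\varphi^{k_j}(j_0)$. Let $W_T$ be the set of $F\in X$ for which some $0\ne\mathfrak u\subsetneq\mathfrak g_{j_0}$ satisfies
$$\deg(\varphi^{k_j}\mathfrak u,F_j)\ge0\quad\text{for all }j\in T.$$
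For fixed $\mathfrak u$, this condition has codimension at least $c_0$, by Lemma 7. The Grassmannians of $\mathfrak g_{j_0}$ are projective of dimension at most $N^4$. So $W_T$ is closed of codimension $>e$. By Lemma 6, we may shrink $\Sigma$ so that $F(b)$ avoids every $W_T$.

Suppose $\mathfrak h_b$ is not semisimple as a representation. The Zariski closure of the Galois image in $\operatorname{Aut}(\mathfrak h_b)$ then has a nontrivial unipotent radical. All derivations of $\mathfrak h_b$ are inner, so the Lie algebra of this radical is a nonzero Galois-stable nilpotent subalgebra $\mathfrak n\subset\mathfrak h_b$.

Let $\mathfrak u$ be the direct sum of the projections of $\mathfrak n\otimes\overline{\mathbb Q}_p$ to the simple ideals. It descends to a subrepresentation of $\mathfrak h_b$. Each projection is proper, because it is nilpotent. Each is nonzero, by the transitivity in Step 1. Therefore
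$$\mathbf D(\mathfrak u)=\bigoplus_{j\in J'}\mathfrak u_j,\qquad 0\ne\mathfrak u_j\subsetneq\mathfrak g_j,\qquad\varphi\,\mathfrak u_j=\mathfrak u_{\varphi(j)}.$$

Consider an orbit $O$ with $n_O$ active indices. The inactive indices contribute $0$ to the degree. Fewer than $c_0$ active indices contribute a nonnegative amount, each at most $dN^2$. Every other active index contributes at most $-1$. So $O$ contributes at most $C-n_O$.

Since $J'$ is large, summing over $O$ gives $\deg\mathbf D(\mathfrak u)<0$. This contradicts purity.

**Step 3: finitely many Galois Lie algebras.** By Step 2, $\mathfrak h_b$ is a summand of the semisimplification of $\operatorname{End}H^d_{\text{ét}}$. By Faltings's lemma, we may shrink $\Sigma$ so that all $\mathfrak h_b$ are isomorphic to one semisimple representation $R$.

Their brackets are points of the variety of Galois-invariant Lie brackets on $R\otimes\overline{\mathbb Q}_p$. At a semisimple bracket, the coboundary map from $\operatorname{End}R$ to the 2-cocycles is surjective, by Whitehead's lemma. It remains surjective on Galois invariants, because $\operatorname{End}R$ is semisimple. So the orbit of this bracket under $\operatorname{Aut}_{\mathrm{Gal}_K}(R\otimes\overline{\mathbb Q}_p)$ is open.

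A variety has finitely many open orbits. We may therefore assume that all $\mathfrak h_b\otimes\overline{\mathbb Q}_p$ are isomorphic as Lie algebras with Galois action.

**Step 4: the contradiction.** Put $\mathfrak g'=\bigoplus_{j\in J'}\mathfrak g_j$. Apply $\mathbf D$, extended linearly on morphisms, to the isomorphisms of Step 3. The filtrations $(F_j(b))_{j\in J'}$ then lie in one orbit of the centralizer of $\varphi$ in $\operatorname{Aut}(\mathfrak g')$. This centralizer has dimension
$$\dim(\mathfrak g')^{\varphi}\le N^2\,\#(J'/\varphi),$$
since a fixed vector is determined by one component in each orbit. On the other hand,
$$\dim\prod_{j\in J'}X_j>C\,\#(J'/\varphi)\ge N^2\,\#(J'/\varphi)+e.$$
By Lemma 6, $\Sigma$ is not dense, a contradiction. ∎

## 3. Reductions and covers

Suppose Theorem 2 is false. Choose infinitely many integral points as in its statement whose subvarieties are pairwise not translates. Take a positive-dimensional component of their Zariski closure, and a proper birational map onto it from a smooth quasi-projective variety $B$. After enlarging $S$, properness lifts a dense subset of our points to integral points of $B$.

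By constructibility, $Y\to G\times B$ is finite and unramified over a dense open $B^\circ\subset B$. We may enlarge $K$, and we keep it Galois over $\mathbb Q$. It suffices to prove:

> **(T)** Over some dense open subset of $B$, the subvarieties $a(Y_b)$ are translates of one another.

Translation over $\mathbb C$ is enough, since the transporter between two fibres over $\overline{\mathbb Q}$ is a $\overline{\mathbb Q}$-variety.

### 3.1. Removing the stabilizer

Connected subgroups of $G$ are defined over $\overline{\mathbb Q}$, because their torsion points are dense. In particular there are countably many. Let $G_0$ be the identity component of the stabilizer of the image of the geometric generic fibre. We may assume it is defined over $K$.

The image $I\subset G\times B^\circ$ of $Y|_{B^\circ}$ is $G_0$-stable. Let $Y'$ be the normalization of $I/G_0$. The normalization of $I$ is then $Y''=Y'\times_{G/G_0}G$. The map $Y|_{B^\circ}\to Y''$ is finite, unramified and dominant with normal target, so it is étale.

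It follows that $Y'\to B^\circ$ is smooth with geometrically connected fibres, and that $Y'\to(G/G_0)\times B^\circ$ is finite and unramified. Let $d$ be the relative dimension of $Y'$. If $d=0$, then (T) holds, so assume $d\ge1$. Shrinking $B^\circ$, we may assume that $Y'$ is a log smooth family $\overline Y{}'\setminus D'$.

The map $G\to G/G_0$ splits as a map of real Lie groups: split it on $H_1$ and extend $\mathbb R$-linearly. So $Y|_{B^\circ}\to Y'$ is a finite covering followed by a map with a continuous section. Consequently:

> **(3.1)** Pullback from $Y'_b$ to $Y_b$ is injective on cohomology with coefficients in any local system over a field of characteristic zero.

**From now on, $G$ denotes $G/G_0$**, and $a\colon Y\to G$ and $a'\colon Y'\to G$ are the induced maps. It suffices to prove (T) for these maps. The image of the generic fibre now has finite stabilizer. Put
$$\Lambda=H_1(G(\mathbb C),\mathbb Z)\subset\operatorname{Lie}G_{\mathbb C},\qquad r=\operatorname{rank}\Lambda,\qquad\Pi=\operatorname{Spec}\mathbb Q[\Lambda],\qquad\Gamma=\pi_1(B^\circ(\mathbb C)).$$
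The group $\Gamma$ surjects onto $\pi_1(B(\mathbb C))$.

### 3.2. Twisted cohomology

The map from $Y$ to the abelian quotient of $G$ extends to the smooth variety $\overline Y$. So, locally on $\overline Y_{\overline{\mathbb Q}}$ and in multiplicative notation,
$$a=a_0\prod_l\lambda_l(t_l).\tag{3.2}$$
Here $a_0$ is a morphism to $G$, the $t_l$ are local equations of the components $D_l$ of $D$, and $\lambda_l$ is a cocharacter of the toric part of $G$. We view $\lambda_l$ in $\Lambda$, as the class of a loop around $D_l$.

Let $Y^+=\overline Y\setminus\bigcup_{\lambda_l\ne0}D_l$. By (3.2), $a$ extends to $Y^+$. Over $B^\circ$, so does the map to $Y'$, since $Y^+$ is normal and $Y'$ is finite over $G\times B^\circ$.

Formula (3.2) also holds for $a'$. There every $\lambda_l$ is nonzero, because $Y'\to G\times B^\circ$ is proper.

A character $\chi$ of $\Lambda$ defines a rank one local system $\mathcal L_\chi$ on $G$. By Ehresmann's theorem and (3.1), we obtain representations of $\Gamma$
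$$U_\chi=H^d(Y'_b,\mathcal L_\chi)\ \subset\ V_\chi=H^d(Y_b^+,\mathcal L_\chi).$$
Since $Y_b^+$ has the homotopy type of a finite complex, $\dim V_\chi\le N$ for some $N$ independent of $\chi$.

For a prime $m$, identify $G[m](\overline{\mathbb Q})$ with $\Lambda/m\Lambda$. Let $\Xi(m)$ be the set of its characters $\chi$ such that $\chi(\lambda_l)\ne1$ whenever $\lambda_l\ne0$. The Galois group permutes the subgroups $\lambda_l(\mu_m)$, so $\Xi(m)$ has the stability required in §2. It omits $O(m^{r-1})$ characters.

**Lemma 8.** *There is a smooth projective family $Z_m\to B$ with a $G[m]$-action whose eigenspaces in degree $d$, for $\chi\in\Xi(m)$, are the $V_\chi$.*

*Proof.* Let $Y_m\to Y^+$ be the pullback of $[m]\colon G\to G$, and normalize $\overline Y$ in $Y_m$. Let $Z_m$ be the functorial resolution of this normalization [Ko, Theorem 3.36]. This resolution is projective, is an isomorphism over the smooth locus, and commutes with smooth morphisms and field extensions. In particular, group actions lift to it.

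Étale locally, take an $m$-th root of $a_0$ and complete the $t_l$ to relative coordinates $t$. The normalization is then étale over $Y_0\times B$, where $Y_0$ is the normalization of affine space in the cover $g^m=\prod\lambda_l(t_l)$. So $Z_m$ is locally étale over $\widetilde Y_0\times B$, where $\widetilde Y_0$ is the resolution of $Y_0$. Hence $Z_m$ is smooth over $B$.

For each $l$, the group $\mathbb G_m$ acts on $Y_0$, and hence on $\widetilde Y_0$, by $t_l\mapsto s^mt_l$ and $g\mapsto\lambda_l(s)g$. It preserves every fibre over $t_l=0$. Its subgroup $\mu_m$ acts by the deck transformations $\lambda_l(\mu_m)$. As $\mathbb G_m$ is connected, these act trivially on the cohomology of such fibres.

So for $\chi\in\Xi(m)$, the $\chi$-part of the cohomology of $Z_{m,b}\setminus Y_{m,b}$ vanishes, by proper base change and the Leray spectral sequence. Thus $H_c^*(Y_{m,b})_\chi\to H^*(Z_{m,b})_\chi$ is an isomorphism. Poincaré duality, applied to $\chi^{-1}$, gives $H^d(Z_{m,b})_\chi\cong H^d(Y_{m,b})_\chi=V_\chi$. ∎

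## 4. Recognizing a family of translates

Let $\mathfrak a$ be the space of invariant 1-forms on $G$. For $\alpha\in\mathfrak a_{\mathbb C}$, the connection $\mathrm d+\alpha$ has monodromy $\chi_\alpha(u)=\exp(-\alpha(u))$.

**Proposition 9.** *Let $\Gamma'\subset\Gamma$ have finite index. Suppose there are finitely many complex representations $W_i$ of $\Gamma'$ and homomorphisms $\kappa_i\colon\Gamma'\to\operatorname{Lie}G_{\mathbb C}$ such that, for all $\alpha$ outside a null set,*
$$\operatorname{tr}(\gamma\mid U_{\chi_\alpha})=\sum_i\operatorname{tr}(\gamma\mid W_i)\,e^{-\alpha(\kappa_i(\gamma))}\qquad(\gamma\in\Gamma').\tag{4.1}$$
*Then (T) holds.*

The proof takes the semiclassical (WKB) limit $\alpha\to\infty$ of the Gauss–Manin connection.

### 4.1. The conormal bundle

Let $B'\to B^\circ_{\overline{\mathbb Q}}$ be the finite étale cover given by $\Gamma'$, and put $L=\overline{\mathbb Q}(B')$. Let
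$$\mathcal N=\{(y,\beta)\in Y'_L\times\mathfrak a:\ \beta\text{ vanishes on }T_yY'_L\}.$$
As $a'$ is unramified on fibres, $\mathcal N$ is a vector bundle over $Y'_L$. So it is geometrically irreducible of dimension $\dim G$. The next lemma is a standard property of Gauss maps.

**Lemma 10.** *The map $\mathcal N\to\mathfrak a_L$ is dominant, hence generically finite étale.*

*Proof.* Embed $L$ in $\mathbb C$. The map $\mathcal N\to T^*G=G\times\mathfrak a$ is a Lagrangian immersion. Suppose its image in $\mathfrak a$ is not dense. The fibre over a general point $\beta$ of the image is smooth and positive-dimensional. By the Lagrangian property, its tangent space is everywhere the annihilator of the tangent space to the image at $\beta$.

Each component of this fibre therefore maps onto a closed subvariety of $G$ with constant tangent space. Such a subvariety is a coset of a connected subgroup, here of positive dimension. There are countably many such subgroups. So for one of them, $G_1$, the closed condition $a'(y)G_1\subset a'(Y'_L)$ holds for all $y$. This contradicts the finiteness of the stabilizer. ∎

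Fix a $\overline{\mathbb Q}$-derivation $\partial$ of $L$. For a local lift $\tilde\partial$ of $\partial$ to $Y'$, put
$$\theta(y,\beta)=\beta\big(\mathrm da'(\tilde\partial)_y\big).$$
This is independent of the lift, so it is a regular function on $\mathcal N$. It is linear in $\beta$.

### 4.2. The spectrum at infinity

Choose $\hbar\in\mathbb C$ and $\beta_1,\beta_2,\beta_3\in\mathfrak a_{\mathbb C}$ such that $\hbar$ and all their coordinates are algebraically independent over $\mathbb Q$. Put
$$\beta_4=\beta_1+\beta_2-\beta_3,\qquad\alpha_s=\beta_s/\hbar.$$
We can arrange that (4.1) holds for all four $\alpha_s$.

Give $\mathbb C$ a nonarchimedean absolute value that is trivial on $\overline{\mathbb Q}(\beta_1,\beta_2,\beta_3)$ and has $|\hbar|<1$. Extend it to $\mathbb C(B')=\operatorname{Frac}(\mathbb C\otimes_{\overline{\mathbb Q}}L)$ by the Gauss norm: $|\sum c_i\otimes f_i|=\max|c_i|$ when the $f_i$ are linearly independent. Let $\mathcal O$ be the valuation ring. The $\mathbb C$-linear extension of $\partial$ preserves $\mathcal O$.

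Let $(M,\nabla_\partial)$ be a differential module over $\mathbb C(B')$ with an $\mathcal O$-lattice stable under $\hbar\nabla_\partial$. The reduction of $\hbar\nabla_\partial$ is linear over the residue field. Let $\operatorname{Sp}(M)$ be its set of eigenvalues in an algebraic closure of that field.

**Lemma 11.** *The set $\operatorname{Sp}(M)$ does not depend on the lattice. Every subquotient $M'$ of $M$ has a stable lattice, and $\operatorname{Sp}(M')\subset\operatorname{Sp}(M)$. Also $\operatorname{Sp}(M_1\otimes M_2)=\operatorname{Sp}(M_1)+\operatorname{Sp}(M_2)$.*

*Proof.* Let $P\in\mathcal O[T]$ lift the characteristic polynomial for one lattice $M^0$. By Cayley–Hamilton, $P(\hbar\nabla_\partial)M^0\subset\varpi M^0$ for some $\varpi\in\mathbb C$ with $|\varpi|<1$. This operator is $\mathbb C$-linear, and any two lattices are commensurable. So a high power of it vanishes on the reduction of any other stable lattice. This gives one inclusion between the two spectra, and symmetry gives the other.

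Finitely generated torsion-free $\mathcal O$-modules are free. Hence a stable lattice induces stable lattices on a submodule and on the quotient, and the resulting exact sequence stays exact after reduction. The last assertion follows from the Leibniz rule. ∎

Let $M_s$ be the degree $d$ hypercohomology, over $\mathbb C(B')$, of the relative logarithmic de Rham complex of $(\overline Y{}',D')$ with differential $\mathrm d+\alpha_s$. Give it the Gauss–Manin connection. By (3.2), the residues of $\alpha_s$ along $D'$ are nonzero $\overline{\mathbb Q}$-linear functions of $\alpha_s$, so they are not integers. By Deligne's comparison and regularity theorems [D1, II, §§6–7], $M_s$ is the generic fibre of the regular connection with monodromy $U_{\chi_{\alpha_s}}$.

**Lemma 12.** *The module $M_s$ is nonzero and has a stable lattice. Its spectrum is the set of values of $\theta$ on the geometric fibre of $\mathcal N$ over $\beta_s$.*

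*Proof.* Write $\beta=\beta_s$ and $R=L(\beta)[\hbar]_{(\hbar)}\subset\mathcal O$. Consider the complex
$$\mathcal K^\bullet=\big(\Omega^\bullet_{\overline Y{}'_L/L}(\log D')\otimes_LR,\ \hbar\,\mathrm d+\beta\wedge\big).$$
By properness, its hypercohomology is finitely generated over $R$.

Modulo $\hbar$, it is the Koszul complex of the logarithmic form $\beta$. This form has no zero on $D'$, because its residues are nonzero constants. Its zero scheme $\mathcal Z$ is therefore the generic fibre of $\mathcal N\to\mathfrak a_L$. By Lemma 10, $\mathcal Z$ is finite, reduced and nonempty. So the Koszul complex has a single cohomology sheaf, namely $\Omega^d|_{\mathcal Z}$ in degree $d$.

By Nakayama's lemma, the hypercohomology of $\mathcal K^\bullet$ is concentrated in degree $d$ and is free, with reduction $H^0(\mathcal Z,\Omega^d|_{\mathcal Z})$. After rescaling $k$-forms by $\hbar^k$ and tensoring with $\mathcal O$, it is a lattice in $M_s$.

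Absolute logarithmic forms, with the same differential, give an extension of $\mathcal K^\bullet$ by $\Omega^1_L\otimes\mathcal K^{\bullet-1}$. Its connecting homomorphism is $\hbar\nabla$, so the lattice is stable. Modulo $\hbar$, the connecting map lifts a relative $d$-form and wedges it with the absolute form $\beta$. Along $\mathcal Z$, after contraction with $\partial$, this is multiplication by $\theta$. ∎

### 4.3. Proof of Proposition 9

The sum in (4.1) is nonempty, since $M_s\neq0$. As $\alpha_1+\alpha_2=\alpha_3+\alpha_4$, the representations $U_{\chi_{\alpha_1}}\otimes U_{\chi_{\alpha_2}}$ and $U_{\chi_{\alpha_3}}\otimes U_{\chi_{\alpha_4}}$ of $\Gamma'$ have a common composition factor. By the Riemann–Hilbert correspondence, $M_1\otimes M_2$ and $M_3\otimes M_4$ have a common nonzero subquotient. Lemmas 11 and 12 now give
$$\theta_1+\theta_2=\theta_3+\theta_4,$$
where $\theta_s=\theta(y_s,\beta_s)$ is algebraic over $L(\beta_s)$.

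Differentiate once with respect to a coordinate of $\beta_1$, and once with respect to a coordinate of $\beta_2$. This kills $\theta_1$, $\theta_2$ and $\theta_3$. So the Hessian of the algebraic function $\theta_4$ of $\beta_4$ vanishes. Therefore
$$\theta_4=\beta_4(\xi)+c,\qquad\xi\in\operatorname{Lie}G\otimes\overline L,\quad c\in\overline L.$$

The point $(y_4,\beta_4)$ is generic on the irreducible variety $\mathcal N_{\overline L}$. Hence $\theta(y,\beta)=\beta(\xi)+c$ on all of $\mathcal N$. Taking $\beta=0$ gives $c=0$. The resulting conditions on $\xi$ are linear over $L$, so we may take $\xi$ rational over $L$.

This identity says that $\mathrm da'(\tilde\partial)-\xi$ is tangent to the fibre. So the vector field $(\xi,\partial)$ on $G\times B'$ is tangent to the closed image of $Y'$. Apply this to a basis of derivations of $L$. Over a dense open subset of $B'$, the flows of these vector fields act by translations between fibres and preserve that image. Nearby fibres are therefore translates, and (T) follows by connectedness. ∎

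## 5. Proof of Theorem 2

### 5.1. The generic character

The cohomology groups of $Y_b^+$ and $Y'_b$ with coefficients in the universal local system $\mathbb Q[\Lambda]$ are finitely generated modules. On some dense open set $\Pi^\circ=\{Q\ne0\}$ they are free and commute with specialization. So $V_\chi$ and $U_\chi$ form algebraic families of representations of $\Gamma$ over $\Pi^\circ$. Let $U_k\subset V_k$ be their generic members, over an algebraic closure $k\supset\overline{\mathbb Q}$ of $\mathbb Q(\Pi)$.

Let $\mathbf M$ be the identity component of the Zariski closure of $\Gamma$ in $\mathrm{GL}(V_k)$, and let $\Gamma'\subset\Gamma$ be its preimage. Write the adjoint group of $\mathbf M/\mathrm{rad}\,\mathbf M$ as $\prod_\nu\mathbf S_\nu$, where each $\mathbf S_\nu$ is simple and is given its split $\mathbb Q$-form. We obtain homomorphisms $\tau_\nu\colon\Gamma'\to\mathbf S_\nu(k)$ with dense image. Put
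$$t_\nu(\gamma)=\operatorname{tr}\operatorname{Ad}\tau_\nu(\gamma)\in k.$$
Call $\nu$ *constant* if $t_\nu(\Gamma')\subset\overline{\mathbb Q}$.

The group $\Gamma'$ is finitely generated. After shrinking $\Pi^\circ$, all these data spread out over an integral finite étale cover $\Pi'\to\Pi^\circ$, and the kernel of $\mathbf M\to\prod\mathbf S_\nu$ has solvable fibres. Write $\tau_{\nu,x}$ for the specialization at $x\in\Pi'(\mathbb C)$.

Shrinking further, we may assume that **every $\tau_{\nu,x}$ has dense image**. Indeed, irreducibility of $\operatorname{Ad}\tau_{\nu,x}$ is an open condition. By Jordan's theorem, there is an integer $q$ such that $q$-th powers commute in every finite subgroup of $\mathbf S_\nu(\mathbb C)$. Some $\tau_\nu(\gamma_1)^q$ and $\tau_\nu(\gamma_2)^q$ do not commute, and this too is an open condition. Finally, an infinite subgroup acting irreducibly on $\operatorname{Lie}\mathbf S_\nu$ is dense.

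### 5.2. If every ν is constant, then (T) holds

This includes the case in which there is no $\nu$. Extend $\Lambda\subset k^\times$ to an embedding $u\mapsto[u]$ of $\Lambda_{\mathbb Q}$. Let $U'$ be a composition factor of the $\Gamma'$-module $U_k$, and let $\gamma\in\Gamma'$.

The module $U'$ is irreducible under $\mathbf M$, so the differences of its weights lie in the root lattice. The eigenvalues of each $\operatorname{Ad}\tau_\nu(\gamma)$ lie in $\overline{\mathbb Q}$. Hence so do all ratios of eigenvalues of $\gamma$ on $U'$.

Let $\delta=\det(\gamma\mid U')$. Spread out the composition series over a further cover of an open subset of $\Pi^\circ$. At a point above $\chi\in\Xi(m)$, the function $\delta$ specializes to the determinant of $\gamma$ on a $\Gamma'$-subquotient of $V_\chi$. This is a root of unity, because by Lemma 8 the connected monodromy group of $V_\chi$ is semisimple.

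Such points are Zariski dense. By Laurent's theorem [La], an irreducible subvariety of a torus with dense torsion points is a torsion coset. Applying this to the closure of the graph of $\delta$ in $\Pi\times\mathbb G_m$ gives $\delta\in\overline{\mathbb Q}^\times\cdot[\Lambda_{\mathbb Q}]$.

Let $\kappa(\gamma)\in\Lambda_{\mathbb Q}$ be the exponent of $\delta$ divided by $\dim U'$. Then $\kappa$ is a homomorphism, and all eigenvalues of $\gamma$ on $U'$ lie in $\overline{\mathbb Q}^\times[\kappa(\gamma)]$. So the irreducible representation $U'\otimes[\kappa]^{-1}$ has its character in $\overline{\mathbb Q}$, and it descends to a representation $W$ over $\overline{\mathbb Q}$.

Summing over composition factors gives
$$\operatorname{tr}(\gamma\mid U_k)=\sum_i\operatorname{tr}(\gamma\mid W_i)\,[\kappa_i(\gamma)].$$
Specializing $[u]\mapsto e^{-\alpha(u)}$ gives (4.1) whenever $Q(\chi_\alpha)\ne0$. Since $\Lambda$ embeds in $\operatorname{Lie}G_{\mathbb C}$, the entire function $Q(\chi_\alpha)$ is not identically zero. Proposition 9 gives (T).

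### 5.3. A nonconstant ν contradicts Proposition 5

Suppose some $\nu$ is nonconstant. Let $m$ be a large prime, and apply §2 to $Z_m$ with $A=G[m]$ and $\Xi=\Xi(m)$. The constants $N$ and $C$, and all constants below, are independent of $m$.

**Step 1: identifying the simple ideals.** Let $x\in\Pi'(\mathbb C)$ lie above $\chi\in\Xi(m)\cap\Pi^\circ$. The Zariski closure of $\Gamma'$ in $\mathrm{GL}(H_{\mathbb C})$ maps to $\mathbf M_x$ through its action on $V_\chi$, and from there onto each $\mathbf S_\nu$.

Exactly one simple ideal $\mathfrak g_{j(\nu,x)}$ maps isomorphically to $\operatorname{Lie}\mathbf S_\nu$. It is $\Gamma'$-stable and isomorphic to $\operatorname{Ad}\tau_{\nu,x}$. The kernel of $\mathbf M_x\to\prod\mathbf S_\nu$ is solvable, so
$$\{j:\chi\in\Xi_j\}=\{j(\nu,x)\}_\nu.$$

Call $j$ *exceptional* if $j=j(\nu,x)$ for some such $x$ and some constant $\nu$. For constant $\nu$, the character of $\operatorname{Ad}\tau_{\nu,x}$ depends only on the connected component of $x$ in $\Pi'(\mathbb C)$. Distinct $\Gamma'$-stable simple ideals are nonisomorphic as $\mathfrak g$-modules, and hence as $\Gamma'$-modules. So there are $O(1)$ exceptional indices, and their characters lie in a fixed finite set.

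**Step 2: the other supports are small.** For each nonconstant $\nu$, choose $\gamma_\nu$ with $t_\nu(\gamma_\nu)\notin\overline{\mathbb Q}$. Let $P_\nu(\chi,T)\in\mathbb Q[\Lambda][T]$ be its minimal polynomial over $\mathbb Q(\Pi)$, with denominators cleared.

For every $c\in\mathbb C$ we have $P_\nu(\cdot,c)\ne0$. Otherwise $c$ would be algebraic and its minimal polynomial over $\mathbb Q$ would divide $P_\nu$, forcing $t_\nu(\gamma_\nu)\in\overline{\mathbb Q}$.

Let $j$ be nonexceptional. If $\Xi_j$ misses $\Pi^\circ$, it lies in the zero set of $Q$. Otherwise, by Step 1, it lies in the zero set of
$$Q(\chi)\prod_{\nu\text{ nonconstant}}P_\nu\big(\chi,\operatorname{tr}(\gamma_\nu\mid\mathfrak g_j)\big).$$
In both cases we have a nonzero Laurent polynomial whose exponents lie in a fixed finite set.

Evertse [Ev] proved that an equation $\sum_{i=1}^qa_i\zeta_i=1$ with $a_i\in\mathbb C^\times$ has boundedly many solutions in roots of unity with no vanishing subsum, the bound depending only on $q$. Apply this to the minimal vanishing subsums of our polynomial. We obtain a constant $E$ and a finite set $\mathcal U\subset\Lambda\setminus\{0\}$ such that:

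> **(5.1)** For nonexceptional $j$, the set $\Xi_j$ is covered by at most $E$ sets of the form $\{\chi:\chi(u)=\zeta\}$ with $u\in\mathcal U$.

For large $m$, no $u\in\mathcal U$ vanishes modulo $m$. Hence $|\Xi_j|\le Em^{r-1}$.

**Step 3: many ideals are active.** Fix a nonconstant $\nu$ and a point $x_0\in\Pi'(\overline{\mathbb Q})$ above an element of some $\Xi(m_0)$. By Step 1, the eigenvalues of $\operatorname{Ad}\tau_{\nu,x_0}(\gamma)$ are algebraic integers. Their degrees are bounded independently of $\gamma$.

Suppose all their conjugates had absolute value 1, for every $\gamma$. By Kronecker's theorem, the trace would take finitely many values. This is impossible on a dense subgroup of $\mathbf S_\nu$. So at some conjugate $x_1$ of $x_0$, some $\operatorname{Ad}\tau_{\nu,x_1}(\gamma)$ has an eigenvalue of absolute value $\ne1$.

This property persists near $x_1$, and $x_1$ lies above a unitary character. So there is a nonempty open subset $\mathcal V\subset\Pi^\circ$ of the compact torus $\operatorname{Hom}(\Lambda,\mathrm U(1))$, each point of which has a lift $x$ with this property.

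Remove from $\mathcal V$ the zero sets of the finitely many $P_\nu(\cdot,c)$, where $c$ is the value at $\gamma_\nu$ of one of the exceptional characters of Step 1. The set $\mathcal V$ remains open and nonempty.

Now let $\chi\in\Xi(m)\cap\mathcal V$, with a lift $x$ as above. The index $j(\nu,x)$ is nonexceptional, and it is active by (2.1). The $m$-torsion points equidistribute in the compact torus. So there is $\varepsilon>0$ such that, for large $m$,
$$\sum_{\substack{j\text{ active}\\ |\Xi_j|\le Em^{r-1}}}|\Xi_j|\ \ge\ |\Xi(m)\cap\mathcal V|\ \ge\ \varepsilon m^r.\tag{5.2}$$

**Step 4: few supports have a short period.** Fix a rational prime $p_0$, unramified in $K$, above which $G$ has good reduction. Choose it so that some $v_0\mid p_0$ has Frobenius equal to a complex conjugation. Let $\sigma\in\mathrm{Gal}_K$ be a Frobenius element at $v_0$.

For $m\ne p_0$, the action of $\sigma$ on $G[m]$ is admissible. This follows from Chebotarev's theorem for the Galois closure of $K(G[m])$ over $\mathbb Q$.

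The points of $G[m]$ fixed by $\sigma^i$ inject into the finite group of points of the reduction of $G$ over the degree $i$ extension of the residue field of $v_0$. So for each fixed $i\ge1$, the map $\sigma^i-1$ is invertible on $\Lambda/m\Lambda$ once $m$ is large.

Fix an integer $c$. Let $j$ be nonexceptional with $q=\operatorname{per}(j)\le c$, and let $\chi\in\Xi_j$. The characters $\chi\circ\sigma^{qi}$, for $0\le i\le E$, all lie in $\Xi_j$. By (5.1), two of them agree on some $u\in\mathcal U$. Thus $\chi$ is trivial on
$$\sigma^{qi}\big(\sigma^{q(i'-i)}-1\big)u\qquad\text{for some }0\le i<i'\le E.$$
For large $m$, these are $O_c(1)$ nonzero elements of $\Lambda/m\Lambda$, and they do not depend on $j$. Each $\chi$ lies in at most $N^2$ supports. Hence
$$\sum_{\substack{j\text{ nonexceptional}\\ \operatorname{per}(j)\le c}}|\Xi_j|=O_c(m^{r-1}).\tag{5.3}$$

**Step 5: conclusion.** Multiply Proposition 5 by $s$ and sum over $s\le Em^{r-1}$. On the right-hand side, the exceptional indices contribute $O(m^{r-1})$. The other indices of period at most $c$ are bounded by (5.3). For the rest we use $\sum_j|\Xi_j|\le N^2m^r$. Together with (5.2), this gives
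$$\varepsilon m^r\ \le\ C\sum_{|\Xi_j|\le Em^{r-1}}\frac{|\Xi_j|}{\operatorname{per}(j)}\ \le\ \frac{CN^2}{c}\,m^r+O_c(m^{r-1}).$$
Choose $c>CN^2/\varepsilon$ and let $m\to\infty$. This is a contradiction.

So every $\nu$ is constant, and (T) holds by §5.2. Theorem 2 is proved. ∎

## 6. Proofs of the remaining statements

**Proof of Theorem 1.** After multiplying by a monomial and making a monomial change of variables, we may assume $\dim\Delta=n\ge1$. (The case of a point is trivial.) Let $\mathcal X$ be a smooth projective toric scheme whose fan refines the normal fan of $\Delta$.

A polynomial $f$ supported in $\Delta$ is a section of the associated line bundle. Its restriction to each orbit is some $f_\tau$, up to a monomial, and every face occurs. So $f$ is nondegenerate exactly when its zero divisor meets every orbit closure transversally. By properness, this condition defines an open subscheme $\mathcal B$ of the affine space of coefficients.

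Over $\mathcal B$, the toric boundary and $\{f=0\}$ together form a relative simple normal crossing divisor. Its complement $Y_f=\mathbb G_m^n\setminus\{f=0\}$ is embedded as a closed subvariety of $\mathbb G_m^{n+1}$ by $x\mapsto(f(x),x)$. The images of $Y_f$ and $Y_g$ are translates exactly when $g(x)=c\,f(tx)$ for some $(c,t)$. By Theorem 2, $\mathcal B(\mathcal O_S)$ meets finitely many orbits of $(\overline{\mathbb Q}^\times)^{n+1}$.

It remains to pass to $S$-units. Suppose $f,g\in\mathcal B(\mathcal O_S)$ and $g(x)=c\,f(tx)$. The vertex coefficients of $f$ and $g$ are $S$-units, so $ct^u\in\mathcal O_S^\times$ for every vertex $u$. The vectors $(1,u)$ generate a subgroup of some finite index $q$ in $\mathbb Z^{n+1}$. Hence $(c,t)^q\in(\mathcal O_S^\times)^{n+1}$. Since $\mathcal O_S^\times$ is finitely generated, such pairs $(c,t)$ form finitely many cosets of $(\mathcal O_S^\times)^{n+1}$. ∎

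**Proof of Corollary 3.** The conditions define an open subscheme of the Hilbert scheme. Apply Theorem 2 to its universal family. Take $D$ empty in the abelian case, and take the intersection with the toric boundary in the toric case. ∎

**Proof of Corollary 4.** Suppose there are infinitely many classes. Applying the reduction at the start of §3 to the Hilbert scheme, we obtain a smooth projective family $Y\to B$ over a smooth connected base. It has a dense set $\Sigma$ of integral points whose fibres have globally generated cotangent bundle and are pairwise nonisomorphic over $\overline{\mathbb Q}$.

The relative Albanese variety is a polarized abelian scheme over $B$, and it spreads out after enlarging $S$. By Faltings [Fa], there are finitely many polarized abelian varieties of given dimension and degree with good reduction outside $S$. So this abelian scheme has constant moduli. It becomes a constant abelian variety $G$ over a finite étale cover given by a level structure.

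By the Chevalley–Weil theorem, we may replace $B$ by this cover after enlarging $K$ and $S$. Choose a zero-cycle $z$ of degree $q>0$ on the generic fibre. The Albanese class of $qy-z$ defines a rational map $a\colon Y\to G$. It is a morphism, because $Y$ is smooth.

On a general fibre, $a$ is a translate of $q$ times an Albanese map. For general $b\in\Sigma$ it is therefore finite and unramified. By Theorem 2, infinitely many of these $Y_b$ have the same image up to translation. They are finite étale covers, of bounded degree, of the normalization of that image. Its fundamental group is finitely generated, so there are only finitely many such covers. This is a contradiction. ∎

## References

[BT] B. Bakker and J. Tsimerman, *The Ax–Schanuel conjecture for variations of Hodge structures*, Invent. Math. 217 (2019).

[D1] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163 (1970).

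[D2] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[Ev] J.-H. Evertse, *The number of solutions of linear equations in roots of unity*, Acta Arith. 89 (1999), 45–51.

[Fa] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).

[Ji] C. Ji, *Convolution monodromy groups and the Shafarevich conjecture for hypersurfaces in tori*, arXiv:2408.08482.

[KM1] T. Krämer and M. Maculan, *Arithmetic finiteness of very irregular varieties*, arXiv:2310.08485.

[KM2] T. Krämer and M. Maculan, *The Shafarevich conjecture for varieties with globally generated cotangent*, arXiv:2503.20570.

[Ko] J. Kollár, *Lectures on Resolution of Singularities*, Ann. of Math. Studies 166 (2007).

[La] M. Laurent, *Équations diophantiennes exponentielles*, Invent. Math. 78 (1984).

[LS] B. Lawrence and W. Sawin, *The Shafarevich conjecture for hypersurfaces in abelian varieties*, Ann. of Math. 202 (2025), 857–1000.

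[LV] B. Lawrence and A. Venkatesh, *Diophantine problems and p-adic period mappings*, Invent. Math. 221 (2020), 893–999.
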